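# Fano manifolds with Griffiths semipositive tangent bundle are homogeneous

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Ustinovskiy's weak Hermitian Campana–Peternell conjecture in every dimension. More generally, a Fano manifold is rational homogeneous if it carries a Hermitian metric, not necessarily Kähler, with nonnegative orthogonal Chern bisectional curvature. If the manifold has no projective space factor, every such metric is built from global holomorphic vector fields. We deduce the classification of compact Kähler manifolds with Griffiths semipositive tangent bundle.

## 1. Introduction

Let $(X,g)$ be a connected complex manifold of dimension $n$ with a smooth Hermitian metric. Write $T=T^{1,0}X$, and let $\nabla$ and $\Omega$ be the Chern connection and its curvature. The metric is *Griffiths semipositive* if
$$\Omega(u,\bar u,w,\bar w)\ge 0\qquad\text{for all }x\in X,\ u,w\in T_x .$$
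It has *nonnegative orthogonal bisectional curvature* if this holds whenever $u\perp w$.

Every rational homogeneous manifold $G/P$ carries a Griffiths semipositive metric. Ustinovskiy conjectured the converse ([U1]; [U2, Conjecture 1.3]).

**Weak Hermitian Campana–Peternell conjecture.** *A compact Hermitian manifold with Griffiths semipositive curvature and positive first Chern–Ricci form is rational homogeneous.*

### Previous results

* For **Kähler** metrics the conjecture follows from Mok's theorem [Mok], and only Hermitian symmetric spaces occur. Seshadri [Se] treated Kähler metrics with nonnegative isotropic curvature. Gu and Zhang [GZ] treated Kähler metrics with nonnegative orthogonal bisectional curvature.
* For **Hermitian** metrics, Ustinovskiy [U1] proved that $X\cong\mathbb P^n$ if the curvature is also Griffiths positive at one point. He obtained partial structure results in [U2]. There he notes that even the existence of one nonzero holomorphic vector field was unknown under the hypotheses of the conjecture.
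* The conjecture holds whenever the **Campana–Peternell conjecture** [CP] on Fano manifolds with nef tangent bundle does. Apart from special classes, this covers dimension at most five (completed by Kanemitsu [Ka]) and, by a recent preprint [OA], dimension six.

An earlier preprint of Q. Yang [QY] asserts homogeneity of compact Kähler manifolds whose tangent bundle is "strongly Griffiths nef". That assertion cannot hold for all Griffiths semipositive metrics, since bielliptic surfaces are flat and not homogeneous. We do not use it.

### New results

Our proof uses the curvature only through the following condition.

> $(*)$ For every nonconstant holomorphic map $f:\mathbb P^1\to X$, every holomorphic section of $f^*T^*$ is parallel for the Chern connection.

**Theorem A.** *For a Fano manifold $X$ the following are equivalent.*

1. *$X$ is rational homogeneous.*
2. *$X$ has a Griffiths semipositive Hermitian metric.*
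3. *$X$ has a Hermitian metric with nonnegative orthogonal bisectional curvature.*
4. *$X$ has a Hermitian metric satisfying $(*)$.*

Positivity of the first Chern–Ricci form makes $X$ Fano, so Theorem A proves the conjecture. The metrics themselves are also rigid.

**Theorem B.** *Let $X$ be a Fano manifold that is not of the form $\mathbb P^k\times Y$ with $k\ge1$, where $Y$ may be a point. Let $g$ satisfy $(*)$, and let $(s_a)$ be a basis of $H^0(X,T)$. Then there is a constant Hermitian matrix $(h^{ab})$ such that*
$$g^{i\bar j}=\sum_{a,b}h^{ab}\,s_a^i\,\overline{s_b^j}.$$
*In particular, these metrics are real analytic and lie in a finite-dimensional family.*

The exclusion is necessary, because every $C^2$-small perturbation of the Fubini–Study metric is Griffiths positive.

**Theorem C.** *Let $X$ be a compact Kähler manifold, or more generally a manifold in Fujiki's class $\mathcal C$. Then $X$ has a Griffiths semipositive Hermitian metric if and only if*
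$$X\cong(\mathbb C^q\times M)/\Pi .$$
*Here $M$ is rational homogeneous or a point, and $\Pi$ is a subgroup of $(U(q)\ltimes\mathbb C^q)\times K$, for some compact subgroup $K\subset\operatorname{Aut}(M)$, acting freely, properly discontinuously and cocompactly.*

**Corollary D.** *A compact Hermitian manifold with Griffiths semipositive curvature whose first Chern–Ricci form is positive at one point is rational homogeneous.*

We do not prove the Campana–Peternell conjecture for nef tangent bundles. Theorem A shows that it is equivalent to the existence of a metric satisfying $(*)$ on such Fano manifolds.

### Method

We follow the scheme of Seshadri [Se], which rests on the work of Brendle and Schoen [BS]. The null directions of a semipositive curvature are invariant under parallel transport. Hence either the orthogonal bisectional curvature is positive and the manifold is a projective space, or the holonomy is reduced and forces symmetry.

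In the Hermitian setting we use Ustinovskiy's torsion-twisted connection [U1]. We show that it preserves the tangent cone of every family of rational curves (Proposition 3.2). For minimal rational curves and Kähler metrics this idea is Mok's [Mok]. Our proof needs no flow.

The twisted connection is in general neither metric nor torsion-free, so Berger's classification is unavailable. We replace it as follows. The holonomy defines a *holomorphic* linear differential equation on vector fields, and the columns of $g^{-1}$ are smooth solutions. If the equation has finite type, these columns are antiholomorphic combinations of holomorphic vector fields. We use Mori theory to prove finite type unless a projective space splits off.

## 2. Holonomy and vector fields

In this section $(X,g)$ is any connected Hermitian manifold.

### The twisted connection

In holomorphic coordinates write $\nabla_{\partial_k}\partial_l=\sum_i\Gamma^i_{kl}\partial_i$. The torsion-twisted connection on $T$ is
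$$D=d+\sum_kB_k\,dz^k,\qquad (B_k)^i_l=\Gamma^i_{lk}.$$
Invariantly, $D^{0,1}=\bar\partial$, and for smooth sections $u,w$ of $T$,
$$D_uw=\nabla_wu+[u,w].\tag{1}$$

For a smooth section $v$ of $T$, let $\nabla'v$ be the endomorphism $w\mapsto\nabla_wv$ of $T$. As a matrix,
$$\nabla'v=(\partial_lv^i)+\sum_kv^kB_k.\tag{2}$$

The local fields $e_j=\sum_ig^{i\bar j}\partial_i$ form a smooth frame of $T$. Differentiating $g(e_j,\overline{\partial_l})=\delta_{jl}$ in $(1,0)$ directions, and then using (1), gives
$$\nabla'e_j=0,\qquad D_{e_j}w=[e_j,w].\tag{3}$$

From now on, **parallel** without qualification means invariant under $D$-parallel transport. A parallel complex subbundle is holomorphic, because $D^{0,1}=\bar\partial$. Sums and intersections of parallel subbundles are parallel subbundles. A parallel bundle map has constant rank.

**Lemma 2.1.** *If $U,V\subset T$ are parallel subbundles, then the tensor*
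$$L_{U,V}:U\otimes V\to T/(U+V),\qquad a\otimes b\mapsto[a,b],$$
*is parallel. Consequently, the sections of $V$ and their iterated brackets span a parallel integrable subbundle $\langle V\rangle$.*

*Proof.* The tensor is holomorphic, so $D^{0,1}L_{U,V}=0$. By (3), the Jacobi identity
$$[e_j,[a,b]]=[[e_j,a],b]+[a,[e_j,b]]$$
gives $D_{e_j}L_{U,V}=0$ for every $j$. This proves the first claim. Taking $U=V$ shows that $V+[V,V]$ is a parallel subbundle. Iterate until the rank stops increasing. ∎

### The holonomy equation

Let $\mathfrak h_x\subset\operatorname{End}T_x$ be the complex span of the holonomy Lie algebra of $D$ at $x$. These spaces form a parallel, hence holomorphic, subbundle $\mathfrak h\subset\operatorname{End}T$. It contains the values of the curvature of $D$.

If the holonomy group preserves a closed algebraic cone in $T_x$, then so does $\exp\mathfrak h_x$, because the stabilizer of the cone is a complex algebraic group. In particular, $\mathfrak h$ preserves every parallel subbundle of $T$.

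Define
$$\Theta v=\nabla'v\bmod\mathfrak h .$$

**Lemma 2.2.** *The operator $\Theta:T\to(\operatorname{End}T)/\mathfrak h$ is a holomorphic differential operator of order at most one, and $\Theta e_j=0$.*

*Proof.* The matrices $\partial B_k/\partial\bar z^l$ are curvature components of $D$, so they lie in $\mathfrak h$. Thus $B_k\bmod\mathfrak h$ is a holomorphic section of $(\operatorname{End}T)/\mathfrak h$. Now use (2) and (3). ∎

Let $\mathscr D$ be the sheaf of holomorphic differential operators. In local holomorphic frames, the equation $\Theta v=0$ reads $\sum_i\Theta_{ri}v^i=0$ with $\Theta_{ri}\in\mathscr D$. It defines a coherent left $\mathscr D$-module $\mathscr M$ on $X$. Locally $\mathscr M$ has generators $m^1,\dots,m^n$ and relations $\sum_i\Theta_{ri}m^i=0$. The generators transform as the components of a vector field, so
$$m=\sum_im^i\otimes\partial_i$$
is a global section of $\mathscr M\otimes_{\mathcal O}T$.

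For any left $\mathscr D$-module $\mathscr S$, solutions $(v^i)$ with values in $\mathscr S$ correspond bijectively to $\mathscr D$-linear maps $\mathscr M\to\mathscr S$, by $m^i\mapsto v^i$. We will take $\mathscr S=C^\infty$.

Let $\operatorname{Ch}\subset T^*$ be the characteristic variety of $\mathscr M$. We use three standard facts; see [HTT, §§2.2, 2.3, and §4.1 for the analytic setting].

* **(D1)** If $0\ne\xi\in\operatorname{Ch}$, the first-order symbol of $\Theta$ at $\xi$ is not injective. This is immediate from the presentation of $\mathscr M$.
* **(D2)** The ideal of functions vanishing on $\operatorname{Ch}$ is closed under the Poisson bracket. This is the involutivity theorem of Sato–Kawai–Kashiwara and Gabber.
* **(D3)** If $\operatorname{Ch}$ lies in the zero section, then $\mathscr M$ is a holomorphic vector bundle of finite rank with a flat connection.

The Poisson bracket of two fibrewise linear functions on $T^*$ is, up to sign, the Lie bracket of the corresponding vector fields. So for a parallel subbundle $V$ with annihilator $V^\perp\subset T^*$, (D2) gives
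$$\operatorname{Ch}\subset V^\perp\quad\Longrightarrow\quad\operatorname{Ch}\subset\langle V\rangle^\perp.\tag{4}$$

**Proposition 2.3.** *Suppose that $X$ is simply connected and that $\operatorname{Ch}$ lies in the zero section. Then there are finitely many global holomorphic vector fields $s_a,t_a$ with*
$$g^{i\bar j}=\sum_as_a^i\,\overline{t_a^j}.$$
*In particular, $T$ is globally generated.*

*Proof.* By (D3) and simple connectedness, $\mathscr M$ has a global flat frame $(\varepsilon_a)$. Write $m=\sum_a\varepsilon_a\otimes s_a$, with $s_a\in H^0(X,T)$.

On a coordinate chart, the smooth solution $e_j$ defines a $\mathscr D$-linear map $\varphi_j:\mathscr M\to C^\infty$ with $\varphi_j(m^i)=g^{i\bar j}$. Since $\partial_k\varepsilon_a=0$ for all $k$, the function $\varphi_j(\varepsilon_a)$ is antiholomorphic. Call it $\overline{t^j_a}$. Applying $\varphi_j$ to $m^i=\sum_as_a^i\varepsilon_a$ gives the formula on the chart.

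Under a change of coordinates,
$$e'_j=\sum_l\overline{(\partial z'^j/\partial z^l)}\,e_l .$$
Multiplication by an antiholomorphic function is $\mathscr D$-linear on $C^\infty$, so the maps $\varphi_j$ obey the same rule. Hence $t_a=\sum_jt_a^j\partial_j$ is globally defined.

Finally, the $s_a$ span every tangent space because $(g^{i\bar j})$ is invertible. ∎

### Two bounds for the characteristic variety

A *vertex direction* of a cone $A_x\subset T_x$ is a vector $w\neq0$ with $A_x+\mathbb Cw=A_x$.

**Lemma 2.4.** *Let $A\subset T$ be a parallel subset whose fibres are irreducible closed algebraic cones with no vertex direction. Let $V$ be the parallel subbundle spanned by $A$. Then $\operatorname{Ch}\subset V^\perp$.*

*Proof.* Let $0\ne\xi\in\operatorname{Ch}\cap T_x^*$. By (D1) and (2), there is $w\ne0$ such that the endomorphism $w\otimes\xi:u\mapsto\xi(u)w$ lies in $\mathfrak h_x$. Its exponentials preserve $A_x$, and
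$$\exp(t\,w\otimes\xi)u=u+c(t)\,\xi(u)\,w$$
for a nonconstant entire function $c$. Thus $u+\mathbb Cw\subset A_x$ whenever $u\in A_x$ and $\xi(u)\ne0$.

If $\xi$ did not vanish on $A_x$, such $u$ would be dense in $A_x$, and $w$ would be a vertex direction. So $\xi\in V^\perp$. ∎

**Lemma 2.5.** *Let $U,V\subset T$ be parallel subbundles with $U$ integrable. Suppose that*
$$U\to\operatorname{Hom}\bigl(V,\,T/(U+V)\bigr),\qquad a\mapsto L_{U,V}(a,\cdot),$$
*is fibrewise injective. Then $\operatorname{Ch}\subset U^\perp$.*

*Proof.* Let $b$ be a local holomorphic section of a parallel subbundle $W$. By (1), every vector field $v$ of type $(1,0)$ satisfies
$$[b,v]=\nabla_bv-D_vb\equiv(\Theta v)(b)\pmod W .$$
The right side is well defined because $\mathfrak h$ preserves $W$. This is an identity between holomorphic differential operators in $v$. It therefore applies to $m$, and gives
$$[b,m]\in\mathscr M\otimes W,\tag{5}$$
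where $[b,\sigma\otimes v]:=(b\sigma)\otimes v+\sigma\otimes[b,v]$.

Choose coordinates $(y^i,z^\mu)$ in which the fields $\partial_\mu=\partial/\partial z^\mu$ span $U$. Write
$$m=m'+\sum_\mu m^\mu\otimes\partial_\mu,\qquad m'=\sum_im^i\otimes\partial/\partial y^i .$$
Applying (5) with $W=U$ and $b=\partial_\mu$ gives $\partial_\mu m^i=0$ for all $i,\mu$. Applying (5) with $W=V$, and reducing modulo $U+V$, gives
$$\sum_\mu m^\mu\otimes L_{U,V}(\partial_\mu,b)\equiv[b,m'] .$$

Let $b$ run through a local frame of $V$. The injective bundle map in the statement has a local holomorphic left inverse. Hence every $m^\mu$ lies in $\sum_i\mathscr Dm^i$.

So $\mathscr M$ is locally generated by the elements $m^i$, which are killed by all $\partial_\mu$. It is therefore a quotient of a finite sum of copies of $\mathscr D/\sum_\mu\mathscr D\partial_\mu$. The characteristic variety of that module is $U^\perp$. ∎

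## 3. Tangent cones of rational curves are parallel

**Lemma 3.1.** *Nonnegative orthogonal bisectional curvature implies $(*)$. Condition $(*)$ implies that every nonconstant $f:\mathbb P^1\to X$ is free, that is, $f^*T$ is globally generated.*

*Proof.* Let $\alpha\in H^0(\mathbb P^1,f^*T^*)$, and let $\alpha^\sharp$ be the metrically dual section of $f^*T$. The holomorphic $1$-form $\alpha\circ df$ on $\mathbb P^1$ vanishes, so $\alpha^\sharp\perp f'$. In a local coordinate $t$, the Bochner formula gives
$$\partial_t\partial_{\bar t}|\alpha|^2=|\nabla_t\alpha|^2+\Omega\bigl(f',\overline{f'},\alpha^\sharp,\overline{\alpha^\sharp}\bigr)\ge|\nabla_t\alpha|^2 .$$
Thus $|\alpha|^2$ is subharmonic on $\mathbb P^1$, hence constant, and $\nabla\alpha=0$.

Under $(*)$, a nonzero holomorphic section of $f^*T^*$ has no zeros. So $f^*T^*$ has no line bundle summand of positive degree. ∎

The pairs $(f',\alpha^\sharp)$ in this proof are null directions of the curvature. The next proposition is our counterpart of the parallel invariance of the null set in [BS, Se].

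Let $X$ be projective, and let $H$ be an irreducible component of $\operatorname{Hom}(\mathbb P^1,X)$ consisting of nonconstant maps. Fix an affine coordinate $t$ on $\mathbb P^1$ and put
$$\tau:H\to T,\quad\tau(f)=f'(0),\qquad A_H=\overline{\tau(H)} .$$
The component $H$ is invariant under reparametrization. So $A_H$ is an irreducible closed subvariety of $T$, invariant under scalar multiplication.

**Proposition 3.2.** *If $g$ satisfies $(*)$, then $A_H$ is parallel.*

*Proof.* Let $f\in H$ and $p=f'(0)$. Since $f$ is free, $H$ is smooth at $f$, with tangent space $H^0(f^*T)$. Write $f^*T=\mathcal O^q\oplus N$, where $N$ is a sum of line bundles of positive degree. The fibre $N_0$ is the common kernel at $0$ of the global sections of $f^*T^*$.

*Step 1. For each $w\in T_{f(0)}$ there is $s\in H^0(f^*T)$ with $s(0)=w$ and $\nabla_ts(0)=0$.*

Choose a global holomorphic section $s_0$ with $s_0(0)=w$. For $\alpha\in H^0(f^*T^*)$ the function $\alpha(s_0)$ is constant, and $\nabla\alpha=0$. Hence $\alpha(\nabla_ts_0)=0$, so $\nabla_ts_0(0)\in N_0$.

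Since every summand of $N$ has positive degree, $N$ has a global section $s_1$ with $s_1(0)=0$ whose derivative at $0$ is $\nabla_ts_0(0)$. Take $s=s_0-s_1$.

*Step 2. Horizontal vectors are tangent to $A_H$.*

In coordinates, $\nabla_ts=\partial_ts+\sum_ks^kB_kf'$. Hence
$$d\tau_f(s)=\bigl(s(0),\partial_ts(0)\bigr)=\Bigl(w,\,-\sum_kw^kB_k\,p\Bigr).$$
Identifying real tangent vectors with their $(1,0)$ parts, this is exactly the $D$-horizontal lift of $w$ at $p$.

The set $\tau(H)$ contains a dense Zariski open subset of $A_H$. By continuity, the horizontal distribution is tangent to $A_H$ at every smooth point of $A_H$.

*Step 3. Parallel transport preserves $A_H$, including its singular points.*

Let $Z$ be the horizontal lift of a smooth real vector field on $X$. Its flow $\Phi_r$ is defined for all $r\in\mathbb R$ and acts by parallel transport. Let $\psi$ be a compactly supported smooth form of degree $2\dim A_H$ on $T$, and put $\psi_r=\Phi_r^*\psi$. Then
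$$\frac d{dr}\int_{A_H}\psi_r=\int_{A_H}d(\iota_Z\psi_r)+\int_{A_H}\iota_Z\,d\psi_r .$$
The first integral vanishes because the current of integration over an analytic set is closed (Lelong's theorem). The second integrand restricts to zero on the smooth locus of $A_H$, by Step 2 and for degree reasons.

So $\Phi_r$ preserves the current $[A_H]$, and hence its support $A_H$. Every piecewise regular path is a concatenation of integral curves of vector fields. Since $A_H$ is closed, invariance along all paths follows by approximation. ∎

## 4. Finite type on Fano manifolds

In this section $X$ is Fano and $g$ satisfies $(*)$. We prove the following.

**Proposition 4.1.** *If $X$ is not of the form $\mathbb P^k\times Y$ with $k\geq1$, then $\operatorname{Ch}$ lies in the zero section.*

We use these standard facts about a Fano manifold [Ko, KM]. It is simply connected, has no nonzero holomorphic forms of positive degree, and contains a rational curve on which the tangent bundle is ample. Numerically trivial line bundles on it are trivial, and nef line bundles are semiample. Its cone of curves is spanned by finitely many extremal rays. Each extremal ray $R$ contains the class of a rational curve, and has a contraction $\pi_R$ with connected fibres that contracts exactly the curves with class in $R$.

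We also use three published theorems.

* **(F1)** [Hö, Theorem 1.4] If the tangent bundle of a rationally connected projective manifold is the direct sum of two integrable subbundles, then the splitting comes from a product decomposition of the manifold.
* **(F2)** [Ke], [HM, Corollary 1] Take a proper, dominating irreducible component of the space of rational curves on a projective manifold, of anticanonical degree $p+2$. At a general point $x$, the variety $\mathcal C_x\subset\mathbb P(T_x)$ of tangent directions of its members has dimension $p$ and smooth normalization.
* **(F3)** [CMSB, Corollary 0.4] A Fano manifold of dimension $k$ on which every rational curve has anticanonical degree at least $k+1$ is $\mathbb P^k$.

**Lemma 4.2.** *Let $Z$ be a Fano manifold and $E\subset T_Z$ an integrable holomorphic subbundle. If every extremal ray of $Z$ contains the class of a curve tangent to $E$, then $E=T_Z$.*

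*Proof.* Let $Q=T_Z/E$, of rank $r$. Bott's partial connection induces a holomorphic connection on the pullback of $Q$ to the normalization of any curve tangent to $E$. So $\det Q$ has degree zero on every extremal ray, and is therefore trivial. The inclusion $\det Q^*\subset\bigwedge^rT_Z^*$ now gives a nonzero holomorphic $r$-form. Hence $r=0$. ∎

### The foliations of the extremal rays

**Lemma 4.3.** *For each extremal ray $R$ there is a nonzero parallel integrable subbundle $W_R\subset T$ that equals $\ker d\pi_R$ along the general fibres of $\pi_R$.*

*Proof.* Rational curves with class in $R$ are free, so their deformations dominate $X$. Thus the general fibre of $\pi_R$ has dimension $k\ge1$.

Let $X^\circ$ be the preimage of a smooth dense open subset of the target over which $\pi_R$ is smooth. Let $W^\circ=\ker d\pi_R|_{X^\circ}$. Its total space is irreducible of dimension $n+k$.

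A fibre $F\subset X^\circ$ is Fano by adjunction. Choose $f:\mathbb P^1\to F$ with $f^*T_F$ ample, and let $H$ be the component of $\operatorname{Hom}(\mathbb P^1,X)$ containing $f$. All members of $H$ are contracted by $\pi_R$, so $A_H\subset\overline{W^\circ}$.

Global sections of $f^*T$ take arbitrary values at $0$. Global sections of $f^*T_F$ vanishing at $0$ have arbitrary derivative there. Hence $d\tau_f$ has rank at least $n+k$, and $A_H=\overline{W^\circ}$.

The fibres of $A_H$ over $X^\circ$ are linear subspaces. By Proposition 3.2, $W_R:=A_H$ is a parallel subbundle. It is integrable on $X^\circ$, hence everywhere. ∎

For distinct extremal rays $R,S$, write $L_{RS}=L_{W_R,W_S}$.

**Lemma 4.4.** *If $R\ne S$, then $W_R\cap W_S=0$. Moreover:*

1. *If $L_{RS}\ne0$, then $a\mapsto L_{RS}(a,\cdot)$ is injective on every fibre of $W_R$.*
2. *If $L_{RS}=0$, then $\det W_R$ has degree zero on $S$.*

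*Proof.* The map $(\pi_R,\pi_S)$ contracts no curve. It is therefore finite, and immersive at a general point. So $W_R\cap W_S$ vanishes at one point, and hence everywhere.

Let $F=\pi_R^{-1}(y)$ be a general fibre, and let $Y_R$ be the target of $\pi_R$. Consider the map
$$\gamma:F\to\operatorname{Gr}(\operatorname{rk}W_S,\,T_yY_R),\qquad x\mapsto d\pi_R(W_{S,x}).$$
It pulls the Plücker line bundle back to $(\det W_S)^{-1}|_F$.

Use coordinates $(y^i,z^\mu)$ adapted to $\pi_R$. If a section $b$ of $W_S$ has $y$-components $b^i$, then
$$[\partial_\mu,b]\equiv\sum_i(\partial_\mu b^i)\,\partial/\partial y^i\pmod{W_R}.$$
This says that $d\gamma(a)=L_{RS}(a,\cdot)$.

Suppose $L_{RS}\ne0$. By Lemma 2.1 it vanishes nowhere, so $\gamma$ is nonconstant. Then $(\det W_S)^{-1}$ has positive degree on some curve in $F$. All curves in $F$ have class in $R$, so it has positive degree on all of them. Thus $\gamma$ is finite, and is immersive at some point. The map $a\mapsto L_{RS}(a,\cdot)$ is parallel, so it is injective everywhere.

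Suppose $L_{RS}=0$. Then $\gamma$ is constant, so $\det W_S$ has degree zero on $R$. Since $L_{SR}=0$ as well, exchanging $R$ and $S$ gives statement 2. ∎

**Lemma 4.5.** *Suppose that $L_{RS}=0$ for all $S\ne R$. Then $X\cong F\times Y$, where $F$ is Fano of Picard number one and $W_R$ is the pullback of $T_F$.*

*Proof.* If $R$ is the only extremal ray, take $F=X$. Otherwise put
$$W'=\Bigl\langle\sum_{S\ne R}W_S\Bigr\rangle .$$
This is a parallel integrable subbundle. We show that $T=W_R\oplus W'$.

The line bundle $\det W_R$ is positive on $R$, because it restricts to the anticanonical bundle of a general fibre of $\pi_R$. By Lemma 4.4 it has degree zero on all other extremal rays. So it is nef, and a multiple of it defines a morphism $\phi$ to a projective space.

This morphism is constant on the fibres of each $\pi_S$ with $S\ne R$. Hence $d\phi$ kills each such $W_S$, and therefore kills $W'$. On the other hand, $\phi$ is finite on the fibres of $\pi_R$, so $d\phi$ is injective on $W_R$ at some point. Thus $W_R\cap W'=0$ at that point, and hence everywhere.

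Next we show that $W_R\oplus W'$ is integrable. Call a local holomorphic vector field $b$ *projectable* if $[b,W_R]\subset W_R$. By the Jacobi identity, brackets of projectable fields are projectable.

Take coordinates $(y,z)$ in which the $\partial/\partial z^\mu$ span $W_R$. The equation $L_{RS}=0$ says that the image of $W_S$ in $T/W_R$ is independent of $z$. Choose a frame of this image depending only on $y$, and lift it to $W_S$. The result is a projectable frame of $W_S$. Taking iterated brackets, we see that $W'$ is locally spanned by projectable fields. Since $W_R$ and $W'$ are each integrable, so is their sum.

The sum contains every $W_S$, including $W_R$, so it equals $T$ by Lemma 4.2. By (F1), $X\cong F\times Y$ with $W_R$ the pullback of $T_F$. A general fibre of $\pi_R$ is a leaf of $W_R$, hence a slice $F\times\{y\}$. All curves in this slice have class in $R$, and $N_1(F)\to N_1(X)$ is injective. So $F$ has Picard number one. ∎

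### Factors of Picard number one

The next lemma is a known elementary fact, used in the work of Hwang and Mok. We include a proof.

**Lemma 4.6.** *Let $\mathcal C\subset\mathbb P(E)$ be an irreducible projective variety with smooth normalization. If its affine cone $\widehat{\mathcal C}$ has a vertex direction, then $\mathcal C$ is a linear subspace.*

*Proof.* Let $w$ be a vertex direction and $p=\dim\mathcal C$. Choose a complement $E'$ of $\mathbb Cw$. Then $\widehat{\mathcal C}=A'\times\mathbb Cw$ for an irreducible cone $A'\subset E'$ of dimension $p$. The map $a\mapsto[a+w]$ identifies $A'$ with an open subset of $\mathcal C$. So the normalization of $A'$ is smooth.

Let $\mathcal R$ be the graded coordinate ring of $A'$, and $\widetilde{\mathcal R}$ its normalization. Then $\widetilde{\mathcal R}$ is nonnegatively graded, with degree-zero part $\mathbb C$. It is regular of dimension $p$ at its homogeneous maximal ideal. By graded Nakayama, it is generated as an algebra by $p$ homogeneous elements of positive degree. Therefore
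$$\dim\mathcal R_1\le\dim\widetilde{\mathcal R}_1\le p .$$
Thus the $p$-dimensional variety $A'$ spans a linear space of dimension at most $p$, and so it is linear. ∎

**Lemma 4.7.** *In the situation of Lemma 4.5, suppose that $F$ is not a projective space. Then there is a parallel subbundle $V\subset T$ such that $\operatorname{Ch}\subset V^\perp$ and some curve with class in $R$ is tangent to $V$.*

*Proof.* Among the rational curves with class in $R$, choose one of minimal anticanonical degree $p+2$. Let $H$ be the component of $\operatorname{Hom}(\mathbb P^1,X)$ containing its normalization. Let $\mathcal K$ be the corresponding component of the normalized space of rational curves. Since $R$ is extremal and the degree is minimal, $\mathcal K$ is proper.

All members of $\mathcal K$ are free. So the evaluation map from the universal $\mathbb P^1$-bundle over $\mathcal K$ to $X$ is smooth and proper [Ko, II.2.15, II.3.5.4]. Its Stein factorization is a connected étale cover of the simply connected manifold $X$. Hence its fibres are connected and smooth, and so irreducible.

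For general $x$, the fibre $(A_H)_x$ is therefore the affine cone over an *irreducible* variety $\mathcal C_x$. By (F2), $\mathcal C_x$ has dimension $p$ and smooth normalization. By Proposition 3.2, all fibres of $A_H$ are linearly isomorphic to this one.

We claim that $\mathcal C_x$ is not linear. Suppose it is. Then $E:=A_H$ is a parallel subbundle of $W_R$ of rank $p+1$. For general $f\in H$, by [Ko, IV.2.9],
$$f^*T=N\oplus\mathcal O^{\,n-p-1},\qquad N=\mathcal O(2)\oplus\mathcal O(1)^p .$$
If $s$ is a section of $N$ vanishing at $0$, then $d\tau_f(s)=(0,\partial_ts(0))$ is tangent to $E$. Hence $N_0\subset E_{f(0)}$. Reparametrizing and comparing ranks gives $N=f^*E$.

Thus $f^*E$ is ample and $f^*(T/E)$ is trivial. The tensor $L_{E,E}$ therefore vanishes along $f$, and so vanishes everywhere by Lemma 2.1. So $E$ is integrable.

Restrict $E$ to the slice $F\times\{y\}$ containing the image of $f$. Lemma 4.2 gives $E=T_F$ there, so $p+1=\dim F$. By minimality of the degree and (F3), $F$ is a projective space. This contradiction proves the claim.

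By Lemma 4.6, the fibres of $A_H$ have no vertex direction. Let $V$ be the span of $A_H$. Lemma 2.4 gives $\operatorname{Ch}\subset V^\perp$, and the members of $H$ are tangent to $V$. ∎

### Proof of Proposition 4.1

For each extremal ray $R$ we find a parallel subbundle $V_R$ such that $\operatorname{Ch}\subset V_R^\perp$ and some curve with class in $R$ is tangent to $V_R$.

* If $L_{RS}\ne0$ for some $S\ne R$, take $V_R=W_R$. Lemmas 4.4 and 2.5 give $\operatorname{Ch}\subset W_R^\perp$.
* Otherwise Lemma 4.5 gives $X\cong F\times Y$. By hypothesis $F$ is not a projective space, so Lemma 4.7 provides $V_R$.

Put $V=\sum_RV_R$. Then $\operatorname{Ch}\subset\langle V\rangle^\perp$ by (4), and $\langle V\rangle=T$ by Lemma 4.2. ∎

## 5. Proofs of the main results

**Proof of Theorem B.** Propositions 4.1 and 2.3 express $g^{i\bar j}$ as a finite sum of terms $s^i\,\overline{t^j}$ with $s,t\in H^0(X,T)$. Expanding in a basis gives the stated formula with some constant matrix $h$. Since $(g^{i\bar j})$ is Hermitian, we may replace $h$ by its Hermitian part. ∎

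**Proof of Theorem A.** If $X$ is homogeneous, then $T$ is a quotient of the trivial bundle $H^0(X,T)\otimes\mathcal O$. The quotient of a constant metric is Griffiths semipositive. This gives $1\Rightarrow2$. The implication $2\Rightarrow3$ is trivial, and $3\Rightarrow4$ is Lemma 3.1.

Assume 4. We show by induction on the dimension that $T$ is globally generated. If $X$ has no projective space factor, this follows from Propositions 4.1 and 2.3.

Otherwise $X=\mathbb P^k\times Y$ with $k\ge1$, where $Y$ is Fano or a point. Identify $Y$ with a slice. Then $T_Y^*$ is a holomorphic subbundle of $T^*|_Y$, and we give it the induced metric. For nonconstant $f:\mathbb P^1\to Y$, a holomorphic section of $f^*T_Y^*$ is Chern-parallel as a section of $f^*T^*$. The Chern connection of a holomorphic subbundle is the orthogonal projection of the ambient one. So the section is also Chern-parallel in $f^*T_Y^*$.

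Thus $Y$ has a metric satisfying $(*)$. By induction $T_Y$ is globally generated, and hence so is $T$.

It follows that $\operatorname{Aut}(X)$ acts transitively on $X$. By Borel–Remmert [BR], a compact homogeneous Kähler manifold is the product of a torus and a rational homogeneous manifold. Since $X$ is simply connected, it is rational homogeneous. ∎

**Proof of Theorem C.** Suppose that $X$ has a Griffiths semipositive metric. Then $T$ is nef, and a manifold in class $\mathcal C$ with nef tangent bundle is Kähler [De2, Corollary 1.6]. The first Chern–Ricci form is a closed semipositive representative of $2\pi c_1(X)$. By Yau's theorem [Y], it is the Ricci form of a Kähler metric.

Apply the Cheeger–Gromoll theorem [CG] to this Kähler metric. The universal cover splits holomorphically and isometrically as $\mathbb C^q\times M$, with $M$ compact and simply connected. Deck transformations preserve the splitting. So they lie in $(U(q)\ltimes\mathbb C^q)\times K$, where $K$ is the compact group of holomorphic isometries of $M$.

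Now pull the original Hermitian metric back to $\mathbb C^q\times M$. The bundle $T_M$ is a quotient of the restriction of the tangent bundle to a slice. So it is Griffiths semipositive, and in particular nef. By the main theorem of [DPS], a simply connected compact Kähler manifold with nef tangent bundle is Fano or a point. By Theorem A, $M$ is rational homogeneous or a point.

Conversely, given $M$, $K$ and $\Pi$, choose a $K$-invariant Hermitian inner product on $H^0(M,T_M)$. The quotient metric on $T_M$ is $K$-invariant and Griffiths semipositive. Its product with the flat metric on $\mathbb C^q$ descends to $X$. ∎

**Proof of Corollary D.** The line bundle $K_X^{-1}$ is semipositive everywhere and positive at one point. By the Siu–Demailly criterion [De1], $X$ is Moishezon, hence in class $\mathcal C$. So $X=(\mathbb C^q\times M)/\Pi$ as in Theorem C.

By hypothesis $c_1(X)^n>0$. If $q>0$, the product metric constructed above would give $c_1(X)^n=0$. Hence $q=0$ and $\Pi$ is finite. Finally,
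$$1=\chi(\mathcal O_M)=|\Pi|\,\chi(\mathcal O_X),$$
so $\Pi$ is trivial and $X=M$. ∎
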